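\documentclass[a4paper,10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern,enumerate,amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sp}{\mathbb{S}^2}
\newcommand{\To}{\mathbb{T}^2}
\newcommand{\mc}{\mathcal}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\GL}{GL}

\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
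\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Liv\v{s}ic theorem and Burnside problem]{Liv\v{s}ic theorem for periodic data of finite order and the Burnside problem on surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a group of $C^\infty$ diffeomorphisms of a closed surface is finite whenever its elements have uniformly bounded order. No invariant measure is assumed, and the main case is the sphere. We deduce a Liv\v{s}ic type theorem: a H\"older cocycle of smooth surface diffeomorphisms over a hyperbolic homeomorphism has periodic data of bounded order if and only if it becomes a coboundary on a finite cover of the base.
\end{abstract}

\maketitle

\section{Introduction}

The periodic orbits of a hyperbolic system are expected to detect every obstruction to simplifying a cocycle over it. Let $f\colon M\to M$ be a hyperbolic homeomorphism and let $\Phi$ be a H\"older map from $M$ to a group. The \emph{periodic data} of $\Phi$ are the products
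\[
\Phi^{(n)}(p)=\Phi(f^{n-1}p)\cdots\Phi(fp)\Phi(p),\qquad p\in\Fix(f^n),\ n\geq1.
\]
For groups with a complete bi-invariant distance, Liv\v{s}ic \cite{Liv71,Liv72} proved that trivial periodic data force $\Phi$ to be a \emph{coboundary}, that is, of the form $\Phi(x)=u(fx)u(x)^{-1}$. Kalinin \cite{Kal11} proved the same for matrix groups. For groups of diffeomorphisms, the first results \cite{NT95} required $\Phi$ to be close to the identity. Kocsard and Potrie \cite{KP16} removed this restriction for diffeomorphisms of the circle and for area-preserving diffeomorphisms of surfaces. Avila, Kocsard and Liu \cite{AKL18} then did so for $C^r$ diffeomorphisms, $r>1$, of any closed manifold.

In this paper we study periodic data of \emph{bounded order}. This means that for some integer $q\geq1$,
\begin{equation}\label{eq:order}
\big(\Phi^{(n)}(p)\big)^q=\id,\qquad\forall p\in\Fix(f^n),\ \forall n\geq1.
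\end{equation}
A cocycle that becomes a coboundary on a finite cover of $M$ satisfies \eqref{eq:order}, and we ask whether there are other examples. The known results on non-trivial periodic data of diffeomorphism cocycles \cite{BK16,Sad19,Sad26} do not apply. They assume either domination or bounds on the derivatives of the periodic data, while a diffeomorphism of order $q$ may have arbitrarily large derivatives. Moreover, Hurtado \cite{Hur17} constructed a cocycle with non-zero Lyapunov exponents all of whose periodic data are conjugate to isometries.

The difficulty is already present for the simplest cocycles. Take finitely many diffeomorphisms and their inverses, let $f$ be the full shift on this alphabet, and let $\Phi$ read the zeroth symbol. The periodic data form the group $G$ that these diffeomorphisms generate. Condition \eqref{eq:order} says that $G$ has \emph{bounded exponent}, and our question is whether $G$ is finite. This is the bounded Burnside problem for diffeomorphism groups, a case of a question attributed to Ghys and Farb (see \cite[Question 1.2]{HKR20}). Burnside proved that complex linear groups of bounded exponent are finite, whereas for abstract groups the answer is negative, by the work of Novikov and Adian.

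Among closed orientable surfaces, only the sphere and the torus present a difficulty \cite{GL17}; see \cite{Seo26} for non-orientable ones. Guelman and Liousse treated groups that preserve a probability measure on the torus \cite{GL14}, and groups of $C^1$ diffeomorphisms of the sphere with a finite orbit \cite{GL17}. For $2$-groups of bounded exponent acting on the sphere, see \cite{GL17,Con18}. Hurtado, Kocsard and Rodr\'iguez Hertz \cite{HKR20} solved the bounded Burnside problem for \emph{area-preserving} $C^\infty$ diffeomorphisms of the sphere. As in \cite{KP16}, the invariant area ensures that the two Lyapunov exponents vanish together, so that Katok's closing lemma gives subexponential growth of derivatives. Without it, one exponent may vanish while the other does not, and the closing lemma does not apply.

\subsection{Main results}

All manifolds below are connected. We call $\Phi$ a \emph{virtual coboundary} if it becomes a coboundary on a finite cover of the base; precise definitions are in \S\ref{sec:cocycles}.

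\begin{thmA}
Let $f\colon M\to M$ be a hyperbolic homeomorphism, $S$ a closed surface and $\Phi\colon M\to\Diff^\infty(S)$ a H\"older cocycle. Then $\Phi$ has periodic data of bounded order if and only if it is a virtual coboundary. That is, there are a finite covering $\pi\colon\hat M\to M$, a lift $\hat f$ of $f$ and a H\"older map $u\colon\hat M\to\Diff^\infty(S)$ such that
\[
\Phi(\pi x)=u(\hat fx)\circ u(x)^{-1},\qquad\forall x\in\hat M.
\]
\end{thmA}

In particular, the algebraic condition \eqref{eq:order} forces all the iterates of $\Phi$ to lie in a compact subset of $\Diff^\infty(S)$. Most of the paper is devoted to the following result, on which Theorem A rests.

\begin{thmB}
Let $S$ be a closed surface. Then every subgroup of $\Diff^\infty(S)$ of bounded exponent is finite.
\end{thmB}

\begin{corollary}
Every subgroup of $\Diff^\infty(\Sp)$ of bounded exponent is smoothly conjugate to a finite subgroup of $\mathrm O(3)$. In particular, no infinite free Burnside group acts faithfully on $\Sp$ by $C^\infty$ diffeomorphisms.
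\end{corollary}

There are three steps. The first works in any dimension: in \S\ref{sec:homoclinic} we attach a group of bounded exponent to a cocycle satisfying \eqref{eq:order}, and show that the cocycle is a virtual coboundary exactly when this group is finite.

The second step (\S\ref{sec:growth}) is the main one. We prove that a finitely generated group as in Theorem B has subexponential growth, and therefore preserves a measure. We make no attempt to bound derivatives. Katok's lemma still shows that the entropy vanishes, so by Yomdin's theory long words are extremely close to semialgebraic maps of subexponential complexity. If the group grew exponentially, some word would crush almost all of the surface onto a curve. We move this curve into general position and use the relation $w^q=\id$ to crush discs to points. This produces an element that maps a disc strictly inside itself.

The third step (\S\ref{sec:finite}) deduces finiteness. Since derivatives are not controlled, the quasiconformal argument of \cite{HKR20} is unavailable. We replace it by an argument about short continua that cut the invariant measure into pieces of mass at most one half.

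\section{Preliminaries and notations}

\subsection{Hyperbolic homeomorphisms}\label{sec:hyp}

We use this term in the sense of \cite[Definition 2.1]{AKL18}. Thus $f$ is a transitive bi-Lipschitz homeomorphism of a compact metric space $(M,d)$. Its local stable and unstable sets $W^s_\loc$ and $W^u_\loc$ are contracted at an exponential rate $\tau>0$ by $f$ and $f^{-1}$ respectively. For nearby $x,y$, the set $W^u_\loc(x)\cap W^s_\loc(y)$ is a single point $[x,y]$, which depends continuously on $(x,y)$. Transitive Anosov diffeomorphisms and transitive subshifts of finite type are examples.

We use the shadowing lemma, its periodic version and the spectral decomposition; see \cite{AH94}. Shadowing is automatically exponential. Precisely, for each $\delta>0$, if the orbits of $x$ and $x'$ are close enough at all times $0,\dots,n$, then comparing both with the orbit of $[x,x']$ gives
\begin{equation}\label{eq:shadow}
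d(f^ix,f^ix')\leq\delta e^{-\tau\min(i,n-i)},\qquad 0\leq i\leq n.
\end{equation}

\subsection{Cocycles and virtual coboundaries}\label{sec:cocycles}

Let $N$ be a closed manifold. A map $\Phi\colon M\to\Diff^\infty(N)$ is \emph{H\"older} if it is H\"older as a map to $\Diff^r(N)$ for every $r$; the exponent may depend on $r$. Its skew-product is $F(x,y)=(fx,\Phi(x)y)$, and we write $F^n(x,y)=(f^nx,\Phi^{(n)}(x)y)$ for $n\in\Z$.

A finite covering $\pi\colon\hat M\to M$ is always given a metric for which $\pi$ is a local isometry. We say that $\Phi$ is a \emph{virtual coboundary} if there are such a covering, a hyperbolic homeomorphism $\hat f$ with $\pi\hat f=f\pi$, and a H\"older map $u\colon\hat M\to\Diff^\infty(N)$ with $\Phi(\pi x)=u(\hat fx)u(x)^{-1}$. If $\pi$ has $D$ sheets, then \eqref{eq:order} holds with $q=D!$.

\begin{theorem}[{\cite[Corollary 1.2]{AKL18}}]\label{thm:AKL}
Let $r>1$. A H\"older cocycle $M\to\Diff^r(N)$ with trivial periodic data over a hyperbolic homeomorphism has the form $u(fx)u(x)^{-1}$, with $u\colon M\to\Diff^r(N)$ H\"older.
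\end{theorem}

If $u$ is normalized to be the identity at a point with dense orbit, it does not depend on $r$. So the theorem also holds for $r=\infty$.

\subsection{Fibered Lyapunov exponents}\label{sec:lyap}

The \emph{fibered exponents} of an ergodic $F$-invariant measure are the Lyapunov exponents of the linear cocycle $(x,y)\mapsto D_y\Phi(x)$.

We use the semi-uniform subadditive ergodic theorem \cite{SS00}: for a subadditive sequence of continuous functions $a_n$ over a continuous map of a compact metric space, $\lim\frac1n\max a_n$ is the supremum of $\lim\frac1n\int a_n\,d\nu$ over ergodic measures $\nu$. In particular, if all fibered exponents vanish, then $\sup_x\norm{D\Phi^{(n)}(x)}=e^{o(\abs n)}$.

\subsection{Diffeomorphisms of finite order}\label{sec:facts}

A group \emph{has exponent $q$} if $g^q=\id$ for all its elements; we do not require $q$ to be minimal. We need the following classical facts.
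\begin{enumerate}
\item[(F1)] A bijection of finite order cannot map a set onto a proper subset of itself.
\item[(F2)] (Burnside, see \cite[\S9]{Lam01}.) Over a field of characteristic zero, a subgroup of $\GL_n$ of exponent $q$ has at most $q^{n^3}$ elements.
\item[(F3)] A finite group of orientation-preserving diffeomorphisms of a closed surface preserves a metric of constant curvature. Suppose it acts trivially on homology. Then it is conjugate into $\mathrm{SO}(3)$ on $\Sp$, it is conjugate to a group of translations on $\To$, and it is trivial in higher genus.
\item[(F4)] (Ker\'ekj\'art\'o, see \cite{CK94}.) A non-trivial orientation-preserving homeomorphism of $\Sp$ of finite order has exactly two fixed points. Every invariant open topological disc contains exactly one of them.
\end{enumerate}

The next lemma is an elementary local form of Newman's theorem.

\begin{lemma}\label{lem:newman}
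Let $v\in\Diff^\infty(N)$ satisfy $v^q=\id$, and put $\kappa=1/(10q)$. Suppose that, in some chart, $\abs{v(x)-x}\leq\kappa\rho$ and $\norm{Dv-I}\leq\kappa$ on the ball $B(x,\rho)$. Then $v=\id$.
\end{lemma}

\begin{proof}
The map $v$ moves the points of the ball by at most $2\kappa\rho$, so the orbit of any $y\in B(x,\rho/2)$ stays in the ball. The vectors $\Delta_j=v^{j+1}y-v^jy$ satisfy $\abs{\Delta_j-\Delta_{j-1}}\leq\kappa\abs{\Delta_{j-1}}$. Hence $\abs{\Delta_j-\Delta_0}\leq\abs{\Delta_0}/2$ for $j<q$. Since $\sum_{j<q}\Delta_j=0$, we get $\Delta_0=0$. So $v$ fixes an open set pointwise. As $v$ is an isometry of some Riemannian metric, it is the identity.
\end{proof}

\subsection{Semialgebraic sets and reparametrizations}\label{sec:sa}

A semialgebraic set has \emph{complexity at most $D$}, where $D\geq2$, if it is a Boolean combination of at most $D$ polynomial inequalities of degree at most $D$. The complexity of a map is that of its graph. A \emph{monotone arc} is a compact arc, possibly reduced to a point, along which every coordinate is monotone.

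When the number of variables is bounded, cylindrical decomposition \cite[Chapters 5 and 11]{BPR06} gives the following, for a constant $C$.
\begin{itemize}
\item A set defined by a first-order formula from at most $D$ sets of complexity at most $D$ has complexity at most $D^C$, and has at most $D^C$ connected components.
\item A compact set of dimension at most one and complexity at most $D$ is a union of at most $D^C$ monotone arcs, each of complexity at most $D^C$.
\end{itemize}
If $\alpha\subset\R^4$ is a monotone arc, then a suitable signed sum $t$ of the coordinates is $2$-Lipschitz on $\R^4$ and satisfies
\begin{equation}\label{eq:monotone}
\abs{t(x)-t(y)}\geq\abs{x-y},\qquad\forall x,y\in\alpha.
\end{equation}

Write $\norm\sigma_r=\max_{1\leq j\leq r}\sup\norm{D^j\sigma}$.

\begin{theorem}[Yomdin, Gromov \cite{Yom87,Gro87}; see also \cite{Bur08}]\label{thm:YG}
Given $r,l,n$, there is $C$ with the following property. Let $\sigma\colon[0,1]^l\to\R^n$ satisfy $\norm\sigma_r\leq L$, with $L\geq1$, and let $B$ be a ball of radius $2$. Then $\sigma^{-1}(B)$ is covered by the images of at most $CL^{l/r}$ maps $\psi\colon[0,1]^l\to[0,1]^l$ of class $C^r$ with $\norm{\sigma\circ\psi}_r\leq1$.
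\end{theorem}

\subsection{Continua in the sphere}\label{sec:continua}

A continuum of finite length $\mc H^1$ is arcwise connected \cite[\S3.2]{Fal85}. The complementary components of a continuum $K\subset\Sp$ are open discs. If $p\notin K$, the \emph{hull of $K$ seen from $p$} is the complement of the component containing $p$. It is again a continuum. We use the following elementary fact.
\begin{enumerate}
\item[(F5)] Let $K,K'$ be disjoint continua not containing $p$, and suppose that their hulls $A,A'$ seen from $p$ intersect. Then $A'\subset A\setminus K$ or $A\subset A'\setminus K'$.
\end{enumerate}

\section{Homoclinic groups, Lyapunov exponents and virtual coboundaries}\label{sec:homoclinic}

In this section $N$ is any closed manifold and $\Phi\colon M\to\Diff^\infty(N)$ is a H\"older cocycle satisfying \eqref{eq:order}. Fix a periodic point $p$ and a multiple $T$ of its period with $\Phi^{(T)}(p)=\id$. For $x\in W^u(p)$ and $y\in W^s(p)$, put
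\[
U(x)=\lim_{j\to\infty}\Phi^{(jT)}(f^{-jT}x),\qquad V(y)=\lim_{j\to\infty}\Phi^{(jT)}(y).
\]
These are infinite compositions of diffeomorphisms that tend to the identity exponentially fast in every $C^r$ norm. So the limits exist in $\Diff^\infty(N)$. Together with their inverses, they are $C^1$ bounded on $W^u_\loc(p)$ and $W^s_\loc(p)$ respectively. No domination is needed for this.

The \emph{homoclinic group} $G$ is the group generated by the elements
\begin{equation}\label{eq:generator}
V(f^nx)\,\Phi^{(n)}(x)\,U(x)=\lim_{j\to\infty}\Phi^{(n+2jT)}(f^{-jT}x),
\end{equation}
where $x\in W^u(p)$, $n\geq0$ and $f^nx\in W^s(p)$. The use of such homoclinic loops goes back to Parry \cite{Par99} and Schmidt \cite{Sch99}.

\begin{theorem}\label{thm:criterion}
The homoclinic group $G$ has exponent $q$. It is finite if and only if $\Phi$ is a virtual coboundary.
\end{theorem}

Theorem A follows at once from this result and Theorem B. We start with the first assertion.

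\begin{lemma}
The group $G$ has exponent $q$.
\end{lemma}

\begin{proof}
Let $h_1,\dots,h_l$ be generators, given by pairs $(x_i,n_i)$ as in \eqref{eq:generator}. The orbit segments from $f^{-jT}x_i$ to $f^{n_i+jT}x_i$ form a periodic pseudo-orbit whose jumps tend to zero as $j\to\infty$. Shadow it by a periodic orbit.

Let $x,\dots,f^nx$ be one of the segments, and let $x',\dots,f^nx'$ be the corresponding part of the periodic orbit. The iterates of $\Phi$ along the orbits of the points $x_i$ are uniformly Lipschitz. A telescoping sum therefore gives
\[
d_{C^0}\big(\Phi^{(n)}(x),\Phi^{(n)}(x')\big)\leq C\sum_{t<n}d_{C^0}\big(\Phi(f^tx),\Phi(f^tx')\big),
\]
and the right side tends to zero with $j$ by \eqref{eq:shadow}. So $h_l\cdots h_1$ is a uniform limit of periodic data, and its $q$-th power is the identity. In particular $h_i^{-1}=h_i^{q-1}$, so every element of $G$ is such a product.
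\end{proof}

The next step is to control the derivatives. The idea of following an orbit in the fiber in spite of vanishing exponents comes from \cite{AKL18}. We need it for homoclinic rather than periodic orbits, and we give a direct proof.

\begin{proposition}\label{pro:zero}
If $G$ is finite, then all fibered exponents of $\Phi$ vanish.
\end{proposition}

\begin{proof}
We first claim that for every $\delta>0$ there is $C_\delta$ such that, for all $x\in M$ and $n\geq0$, some point $x'$ satisfies \eqref{eq:shadow} and
\begin{equation}\label{eq:bounded}
\norm{D\Phi^{(n)}(x')^{\pm1}}\leq C_\delta.
\end{equation}
By transitivity, we can join $p$ to $x$ and $f^nx$ to $p$ by fine pseudo-orbits whose lengths $a,b$ are bounded in terms of $\delta$. Add the past and the future of $p$, and shadow. We get $x'$ with $f^{-a}x'\in W^u_\loc(p)$ and $f^{n+b}x'\in W^s_\loc(p)$. The corresponding element \eqref{eq:generator} lies in the finite set $G$. It differs from $\Phi^{(n)}(x')$ by $C^1$ bounded factors on both sides, and the claim follows.

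Suppose now that an ergodic measure has a non-zero fibered exponent. Reversing time if necessary, assume that it is positive. Let $\lambda>0$ be smaller than the moduli of all the non-zero exponents, and let $\theta$ be a H\"older exponent of $\Phi$ in the $C^1$ norm. Fix $0<\gamma<\min(\lambda,\theta\tau/2)$.

By the Oseledets--Pesin reduction \cite[Supplement]{KH95}, there are almost everywhere an invariant splitting $E^s\oplus E^c\oplus E^u$ of $TN$ and a norm $\abs\cdot'$ with these properties. The norm of a vector is the maximum of the norms of its components. The derivative contracts $E^s$ by $e^{-\lambda}$, expands $E^u$ by $e^\lambda$, and distorts $E^c$ by at most $e^{\gamma/2}$. Finally, $\abs\cdot\leq\abs\cdot'\leq L\abs\cdot$ for a measurable function $L$ with $L\circ F^{\pm1}\leq e^{\gamma/2}L$.

Take a typical orbit $(f^ix,y_i)$. There are $L_0$ and arbitrarily large $n$ such that $L\leq L_0$ at times $0$ and $n$. Put $m_i=\min(i,n-i)$, so that $L\leq L_0e^{\gamma m_i/2}$ at time $i$. Let $x'$ be given by the claim. In exponential charts at $y_i$ and $y_{i+1}$, the map $\Phi(f^ix')$ reads $v\mapsto A_iv+R_i(v)$, where $A_i=D_{y_i}\Phi(f^ix)$ and
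\[
\abs{R_i(v)}\leq C\big(\delta^\theta e^{-\theta\tau m_i}+\abs v^2\big),\qquad
\norm{DR_i(v)}\leq C\big(\delta^\theta e^{-\theta\tau m_i}+\abs v\big).
\]
Give sequences $(v_i)$ the norm $\max_ie^{\gamma m_i}\abs{v_i}'$. On the ball of small radius $\rho$, the sequence $(R_i(v_i))$ has norm at most $C_1(\delta^\theta+\rho^2)$, and $\norm{DR_i(v_i)}'\leq C_1(\delta^\theta+\rho)$. Here $C_1$ does not depend on $n$, $\delta$ or $\rho$.

The linear problem
\[
v_{i+1}=A_iv_i+b_i,\qquad v_0^s=0,\quad v^c_{\lfloor n/2\rfloor}=0,\quad v_n^u=0
\]
has a unique solution. We solve forwards in $E^s$, backwards in $E^u$, and from the middle outwards in $E^c$. This gives geometric series of ratios $e^{\gamma-\lambda}$ and $e^{-\gamma/2}$, so the solution operator is bounded independently of $n$.

Fix $\rho$ small and then $\delta$ small. By Brouwer's theorem, the ball of radius $\rho$ contains a solution of $v_{i+1}=A_iv_i+R_i(v_i)$. This is a true orbit of $F$ over $x'$. The derivatives along it are close to the $A_i$ in the norms $\abs\cdot'$. Hence they preserve the cones $\{\abs{v^u}'\geq\abs{v^s+v^c}'\}$ and expand them by at least $e^\gamma$. Thus $\norm{D\Phi^{(n)}(x')}\geq e^{\gamma n}/(2L_0)$, which contradicts \eqref{eq:bounded} for large $n$.
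\end{proof}

\begin{proof}[End of the proof of Theorem \ref{thm:criterion}]
Suppose that $G$ is finite. Call $x$ \emph{homoclinic} if $f^{-a}x\in W^u(p)$ and $f^bx\in W^s(p)$ for some $a,b\geq0$. Such points are dense, by the shadowing argument above. For homoclinic $x$, the definition of $G$ gives an equality of cosets
\[
\mc U(x):=\Phi^{(a)}(f^{-a}x)\,U(f^{-a}x)\,G=\big(V(f^bx)\,\Phi^{(b)}(x)\big)^{-1}G.
\]
So $\mc U(x)$ depends neither on $a$ nor on $b$, and $\Phi(x)\mc U(x)=\mc U(fx)$.

By Proposition \ref{pro:zero} and \S\ref{sec:lyap}, the Lipschitz constants of $\Phi^{(n)}$ grow subexponentially. Hence, for $y\in W^s_\loc(x)$, consecutive terms of the sequence $\Phi^{(n)}(y)^{-1}\Phi^{(n)}(x)$ are exponentially $C^0$ close, uniformly in $(x,y)$. The limit $H^s_{xy}$ depends continuously on $(x,y)$, and it is a homeomorphism with inverse $H^s_{yx}$. Define $H^u_{xy}$ in the same way with $n\to-\infty$. If $x$ and $y$ are homoclinic, the two formulas for $\mc U$ show that $H^u_{xy}$ and $H^s_{xy}$, when defined, send $\mc U(x)$ to $\mc U(y)$.

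If $x,y$ are nearby homoclinic points, then $[x,y]$ is homoclinic too. So the formula
\[
\mc U(y)=H^s_{[x,y]\,y}\,H^u_{x\,[x,y]}\,\mc U(x)
\]
extends $\mc U$ continuously to a neighborhood of $x$ of uniform size. By density, these extensions agree. Therefore
\[
\hat M=\{(x,u)\in M\times\Homeo(N):u\in\mc U(x)\}
\]
is a covering of $M$ with $\abs G$ sheets, and $\hat f(x,u)=(fx,\Phi(x)u)$ lifts $f$.

The map $\hat f$ inherits the local properties of $f$ and has dense periodic points. By the spectral decomposition, $\hat M$ is a finite union of disjoint open and closed transitive pieces. Replace $\hat M$ by one of them; it still covers $M$, since $f$ is transitive. If $\hat f^n(x,u)=(x,u)$, then $\Phi^{(n)}(x)=\id$. So Theorem \ref{thm:AKL} applies to the lifted cocycle, and $\Phi$ is a virtual coboundary.

Conversely, suppose that $\Phi(\pi x)=u(\hat fx)u(x)^{-1}$. Given $\hat p\in\pi^{-1}(p)$, lift the points $f^{-jT}x$ in \eqref{eq:generator} to points converging to $\hat p$. In the limit, we see that left multiplication by each generator maps the finite set $u(\pi^{-1}(p))$ into itself. So $G$ acts freely on this set and is finite.
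\end{proof}

\begin{remark}
For the locally constant cocycle of the introduction, with the identity among the symbols and $p$ the corresponding fixed point, the homoclinic group is the group generated by the symbols. So Theorem A contains the finitely generated case of Theorem B.
\end{remark}

\section{Subexponential growth as a consequence of bounded exponent}\label{sec:growth}

In this section and the next, $S$ is the round sphere $\Sp\subset\R^3\subset\R^4$ or the product of two round circles $\To\subset\R^4$. We let $G<\Diff^\infty(S)$ be a finitely generated group of exponent $q$ whose elements are isotopic to the identity. The main results of the two sections are the following.

\begin{theorem}\label{thm:growth}
The group $G$ has subexponential growth.
\end{theorem}

\begin{theorem}\label{thm:finite}
If $S=\Sp$ and $G$ has subexponential growth, then $G$ is finite.
\end{theorem}

\begin{proof}[Proof of Theorem B]
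The diffeomorphism group of a non-orientable surface embeds in that of its orientation cover, so we may assume that the surface is orientable. By (F2), after passing to a subgroup of finite index, our group acts trivially on homology. By (F3), only $\Sp$ and $\To$ remain, and there the elements of the group are isotopic to the identity.

Again by (F3), every finite subgroup has order at most $\max(60,2q,q^2)$. So it suffices to show that every finitely generated subgroup $G$ is finite. On the sphere this follows from Theorems \ref{thm:growth} and \ref{thm:finite}. On the torus, $G$ is amenable by Theorem \ref{thm:growth}, so it preserves a probability measure. Finitely generated periodic groups of homeomorphisms of $\To$ with an invariant probability measure are finite, by \cite{GL14} or \cite[Theorem 1.5]{HKR20}.
\end{proof}

Fix a finite symmetric generating set $\mc A$ containing the identity. Let $\abs g$ be the word length and $B_k=\{g:\abs g\leq k\}$. We use the Euclidean distance on $S$. We write $D(x,\rho)$ for the closed ball in $S$, which is a disc for small $\rho$, and $X^\rho$ for the closed $\rho$-neighborhood of $X$ in $S$. Fix $\Lambda\geq1$ such that the generators are $e^\Lambda$-Lipschitz. Computations in coordinates refer to a fixed finite atlas in which every small disc lies well inside a chart.

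\subsection{Entropy and semialgebraic approximation}

A \emph{Bowen $\eps$-ball} along a word $\omega_{k-1}\cdots\omega_0$ is the set of points whose successive images under the word stay within $\eps$ of those of a given point.

\begin{lemma}\label{lem:entropy}
For every $\eps>0$, the surface is covered by $e^{o(k)}$ Bowen $\eps$-balls along any word of length $k$, uniformly in the word.
\end{lemma}

\begin{proof}
Let $F$ be the skew-product over the shift on $\mc A^\Z$ defined by $\omega\mapsto\omega_0$. Take a finite open cover $\mc V$ of $S$ of mesh less than $\eps$. Let $a_k(\omega)$ be the logarithm of the least cardinality of a subcover of $\bigvee_{i<k}(\omega_{i-1}\cdots\omega_0)^{-1}\mc V$. This is a subadditive sequence of continuous functions.

Suppose that $\max a_k$ is not $o(k)$. By \S\ref{sec:lyap}, for some ergodic measure on $\mc A^\Z$, almost every fiber has positive topological entropy. The relative variational principle \cite{LW77} gives an ergodic $F$-invariant measure with positive entropy relative to the base. Ruelle's inequality for random maps \cite{BB95} bounds this entropy by the sum of the positive fibered exponents. Applying it to $F$ and $F^{-1}$, we find one positive and one negative fibered exponent.

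We conclude as in \cite[\S4]{KP16} and \cite[\S3]{HKR20}. Realize the shift as a horseshoe of a surface diffeomorphism. Since the generators are isotopic to the identity, $F$ extends to a smooth skew-product on a closed $4$-manifold, for which our measure is hyperbolic. Katok's closing lemma \cite{Kat80} gives a hyperbolic periodic orbit arbitrarily near its support. This orbit projects into the horseshoe, which is locally maximal. So an element of $G$ has a hyperbolic fixed point, which is impossible for a map of finite order.
\end{proof}

We now apply Yomdin's iteration argument \cite{Yom87} along words.

\begin{lemma}\label{lem:yomdin}
Let $l\in\{1,2\}$ and let $\mc F$ be a family of smooth maps $[0,1]^l\to S$ that is bounded in every $C^r$ norm. For all $r\geq1$ and $\eta>0$ there is $C$ with the following property. For $\sigma\in\mc F$ and $g\in B_k$, the image of $\sigma$ is covered by the images of at most $Ce^{\eta k}$ maps $\varphi\colon[0,1]^l\to S$ with $\norm\varphi_r\leq1$ and $\norm{g\varphi}_r\leq1$.
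\end{lemma}

\begin{proof}
We may increase $r$ so that $2\Lambda/r<\eta/2$. Fix a large integer $n$ and write $g=b_j\cdots b_1$, with $b_i\in B_n$ and $j=\lceil k/n\rceil$. Extend the elements of $B_n$ to a neighborhood of $S$ by composing with the nearest point projection. Dilate $\R^4$ by a large factor $1/\eps$, so that their derivatives of orders $2,\dots,r$ are at most $1$ along $S$. In these coordinates, for $b\in B_n$ and maps $\varphi,\varphi'$ into $S$,
\[
\norm{(\varphi,\varphi')}_r\leq1\quad\Longrightarrow\quad\norm{(\varphi,b\varphi')}_r\leq C_re^{\Lambda n}.
\]

Cut $\sigma$ into a bounded number of pieces $\varphi$ with $\norm{(\varphi,\varphi)}_r\leq1$, and fix a Bowen $\eps$-ball with center $x$. For $i=1,\dots,j$ in turn, apply Theorem \ref{thm:YG} to each map $(\varphi,b_i\cdots b_1\varphi)$ and to the ball of radius $2$ about $(x,b_i\cdots b_1x)$, and replace $\varphi$ by the resulting maps $\varphi\circ\psi$. The final maps cover the part of the image of $\sigma$ that lies in the Bowen ball.

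Each step multiplies the number of maps by at most $C'_re^{2\Lambda n/r}$. This is at most $e^{3\eta n/4}$ if $n$ was chosen large. Summing over the Bowen balls of Lemma \ref{lem:entropy} and undoing the dilation proves the lemma.
\end{proof}

With $l=1$ and $S=\Sp$ we obtain, uniformly over all round circles $c$,
\begin{equation}\label{eq:length}
\mc H^1(gc)\leq e^{o(\abs g)}.
\end{equation}
With $l=2$ we obtain the following.

\begin{proposition}\label{pro:charts}
There are $D_k=e^{o(k)}$ and $\eps_k>0$ with $\frac1k\log\eps_k\to-\infty$ such that every $g\in B_k$ admits a family of at most $D_k$ maps $\varphi\colon[0,1]^2\to S$ with these properties:
\begin{enumerate}[(i)]
\item their images cover $S$, and $\norm\varphi_2\leq1$, $\norm{g\varphi}_2\leq1$;
\item the maps $\varphi$ and $g\varphi$ are $\eps_k$-close in the $C^1$ norm to semialgebraic $C^1$ maps $\bar\varphi,\bar\psi\colon[0,1]^2\to S$ of complexity at most $D_k$.
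\end{enumerate}
\end{proposition}

\begin{proof}
Apply Lemma \ref{lem:yomdin} to finitely many maps whose images cover $S$. Cut each parameter square into squares of side about $e^{-\eta k}$ and rescale them. There are now $O(e^{3\eta k})$ maps. Both $\varphi$ and $g\varphi$ are within $O(e^{-\eta rk})$, in the $C^1$ norm, of their Taylor polynomials of degree $r-1$. Compose these polynomials with the nearest point projection onto $S$, which is smooth and semialgebraic near $S$. Finally take $\eta=r^{-1/2}$, and let $r$ tend to infinity slowly enough with $k$.
\end{proof}

\subsection{Thin sets and small sets}

For the rest of this section, sets and group elements depend on an integer $k$, and all assertions are made for large $k$. We say that $X\subset S$ is
\begin{itemize}
\item \emph{tame} if it is semialgebraic of complexity $e^{o(k)}$;
\item a \emph{tame curve} if it is tame, compact and of dimension at most one;
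\item \emph{thin} if it lies in the $e^{-ak}$-neighborhood of a tame curve, for some $a>0$;
\item \emph{small} if it lies in a union of $e^{o(k)}$ discs of radius $e^{-ak}$, for some $a>0$.
\end{itemize}
The constant $a$ does not depend on $k$. Thin sets are stable under unions of boundedly many terms and under taking exponentially small neighborhoods.

The $\rho$-neighborhood of a tame curve has area at most $e^{o(k)}\rho$, by the decomposition into monotone arcs. Conversely, a tame set of area at most $e^{-ak}$ is thin. Indeed, it contains no disc of radius $e^{-ak/3}$, so it lies within this distance of its boundary, which is a tame curve.

\begin{lemma}\label{lem:images}
Let $X\subset S$ and $u\in G$.
\begin{enumerate}[(i)]
\item If $X$ is tame and $\abs u=O(k)$, there is a tame set $X^*$ with $uX\subset X^*\subset u(X^{\eps})$, where $\frac1k\log\eps\to-\infty$. The bounds are uniform in $u$.
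\item If $X$ is a tame curve and $\abs u=O(k)$, then $uX$ is thin.
\item If $X$ is thin (respectively small) and $\delta>0$ is small enough, then $uX$ is thin (respectively small) for $u\in B_{\delta k}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose $u\in B_{Ck}$, with $C$ an integer. Take the maps given for $u$ by Proposition \ref{pro:charts} and put $\eps'=\eps_{Ck}$. Let $X^*$ be the $\eps'$-neighborhood of the union of the sets $\bar\psi(\bar\varphi^{-1}(X^{\eps'}))$. Then (i) holds with $\eps=4\eps'e^{\Lambda Ck}$.

Now let $Z$ be a tame curve and $\rho\geq0$. By (i), the set $u(Z^\rho)$ lies in a tame set of area at most $e^{2\Lambda\abs u+o(k)}(\rho+\eps)$. This gives (ii) and the thin case of (iii). The small case follows from the Lipschitz bound.
\end{proof}

We next show that few elements can agree at a point with very high precision.

\begin{lemma}\label{lem:points}
There is $A>0$ such that, for all large $m$ and all $x,y\in S$, at most $q^8$ elements $h\in B_m$ satisfy $\abs{hx-y}\leq e^{-Am}$.
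\end{lemma}

\begin{proof}
Suppose this fails for $A=j$ with some $m_j\geq j$, for every integer $j$. Multiplying by the inverse of one of the elements, we get a point $x_j$ and $q^8+1$ elements of $B_{2m_j}$ that move it by at most $2e^{(\Lambda-j)m_j}$.

Fix a non-principal ultrafilter; statements about sequences refer to almost every $j$. Consider the ring of real sequences of size $e^{O(m_j)}$. Call a sequence \emph{null} if it is at most $e^{-Cm_j}$ in modulus for every $C$. The null sequences form an ideal, and all other elements are invertible. So the quotient is a field $\mathbb F$ of characteristic zero (Robinson's asymptotic field).

Let $H$ be the group of sequences $(v_j)$ in $G$ with $\abs{v_j}=O(m_j)$ and $\abs{v_jx_j-x_j}$ null, modulo equality for almost every $j$. It has exponent $q$ and more than $q^8$ elements. The first and second derivatives of $v_j$ have size $e^{O(m_j)}$. So, by the chain rule in a chart at $x_j$, the map $(v_j)\mapsto(Dv_j(x_j))$ is a homomorphism $H\to\GL_2(\mathbb F)$. It is injective, by Lemma \ref{lem:newman} applied on a ball of radius $e^{-Cm_j}$ with $C$ large. This contradicts (F2).
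\end{proof}

\subsection{Proof of Theorem \ref{thm:growth}}

Suppose that $G$ has exponential growth. By submultiplicativity, there is $\chi>0$ with
\[
\#B_m\geq e^{\chi m},\qquad\text{for all integers }m\geq0.
\]
We first find an element that crushes almost the whole surface onto a thin set. The pigeonhole argument used for this is a local version of the one in \cite{HKR20}.

\begin{lemma}\label{lem:singular}
There are $g\in B_k$ and a thin set $E$ such that $g(S\setminus E)\subset E$.
\end{lemma}

\begin{proof}
Put $\sigma=e^{-\chi k/400}$ and let $J$ denote the area Jacobian. Call $g\in B_k$ \emph{regular} if one of its maps $\varphi$ from Proposition \ref{pro:charts} has a parameter $t$ with $J\varphi(t)\geq\sigma$ and $J(g\varphi)(t)\geq\sigma$. We bound the number of regular elements.

At the cost of replacing $\sigma$ by $\sigma/2$ in these inequalities, we may take $t$ at distance at least $\sigma^2$ from the boundary of the square. By the inverse function theorem, $\varphi$ and $g\varphi$ have local inverses on discs of radius comparable to $\sigma^3$. The first derivatives of these inverses are $O(\sigma^{-1})$ and the second are $O(\sigma^{-3})$. Put $x=\varphi(t)$ and $R=\sigma^{-4}$. In coordinates, $g$ on $B(x,1/R)$ and $g^{-1}$ on $B(gx,1/R)$ then have first and second derivatives bounded by $R$.

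Suppose that two regular elements $g,g'$ use the same charts, and that the triples $(x,gx,Dg(x))$ and $(x',g'x',Dg'(x'))$ agree within $R^{-10}$. Then $v=g^{-1}g'$ satisfies $\abs{vx'-x'}=O(R^{-9})$, and $\norm{Dv-I}=O(R^{-2})$ on $B(x',R^{-5})$. By Lemma \ref{lem:newman}, $g=g'$. A triple consists of eight numbers bounded by $R$. So there are $O(R^{88})=O(\sigma^{-352})$ regular elements, which is less than $\#B_k$.

Let $g\in B_k$ be an element that is not regular. At every parameter of each of its maps, we have $J\bar\varphi\leq2\sigma$ or $J\bar\psi\leq2\sigma$. The union of all the sets
\[
\bar\varphi\big(\{J\bar\varphi\leq2\sigma\}\big)\quad\text{and}\quad\bar\psi\big(\{J\bar\psi\leq2\sigma\}\big)
\]
is tame and has area at most $4\sigma D_k$. So it is thin, and its $\eps_k$-neighborhood is the required set $E$.
\end{proof}

The next three lemmas put small and thin sets in general position. They play the role of escape from subvarieties in linear groups \cite{EMO05}.

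\begin{lemma}\label{lem:small}
If $P,P'$ are small and $\delta>0$, then $uP\cap P'=\emptyset$ for some $u\in B_{\delta k}$.
\end{lemma}

\begin{proof}
Cover $P$ and $P'$ by $e^{o(k)}$ discs of radius $e^{-ak}$. We may decrease $\delta$ so that $(A+\Lambda)\delta<a$. By Lemma \ref{lem:points}, at most $q^8$ elements of $B_{\delta k}$ map a given disc so that it meets another given disc. So only $e^{o(k)}$ elements fail, while $\#B_{\delta k}$ grows exponentially.
\end{proof}

\begin{lemma}\label{lem:transverse}
Let $E$ be thin and $\delta>0$. There are $h\in B_{\delta k}$ and a small set $P$ such that
\[
y\in E\ \text{ and }\ hy\in E\quad\Longrightarrow\quad y\in P\ \text{ or }\ hy\in P.
\]
\end{lemma}

\begin{proof}
Write $E\subset Z^\rho$, where $\rho=e^{-ak}$ and $Z$ is a union of $e^{o(k)}$ tame monotone arcs, which we orient. Put
\[
m=\lfloor\delta k\rfloor,\qquad L=4q+1,\qquad s=e^{-\chi m/(10L)},\qquad\rho_1=2e^{\Lambda m}\rho.
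\]
Call a quantity \emph{negligible} if it is at most $e^{Cm}\rho$, for a constant $C$ depending only on $q$ and $\Lambda$. Decreasing $\delta$, we may assume that the negligible quantities below are smaller than both $e^{-Am}$ and $s/100$.

Let $h\in B_m$ and let $\alpha,\alpha'$ be two arcs of $Z$. Apply Lemma \ref{lem:images}(i) to $(\alpha')^{\rho_1}$ and $h^{-1}$, and intersect with $\alpha$. We find that $\alpha\cap h^{-1}((\alpha')^{\rho_1})$ is covered by $e^{o(k)}$ intervals $I\subset\alpha$ satisfying $hI\subset(\alpha')^{2\rho_1}$. Doing this for all pairs of arcs, we obtain $e^{o(k)}$ \emph{intervals of $h$}. Every point $y\in E\cap h^{-1}E$ is within $\rho$ of one of them.

Call a finite set \emph{spread} if it is $s$-separated and its image under $h$ is also $s$-separated. Suppose that, for some $h$, no interval of $h$ contains a spread set of $L$ points. Choose a maximal spread set in each interval. Let $P$ be the union of the discs of radius $2s$ centered at the chosen points and at their images. Then $P$ is small, and by maximality it has the required property.

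It remains to exclude the possibility that every $h\in B_m$ has an interval $I\subset\alpha$ with $hI\subset(\alpha')^{2\rho_1}$ that contains a spread set $y_1<\dots<y_L$. Assume this is so. Define the \emph{type} of $h$ to be the pair $(\alpha,\alpha')$, together with the list of cubes of a grid of side $s/100$ in $\R^4$ that contain the points $y_i$ and $hy_i$. The number of types is at most
\[
e^{o(k)}s^{-8L}=e^{4\chi m/5+o(k)}.
\]
So more than $q^8$ elements have the same type. Fix one of them, $h$, with points $y_i$, and put $y=y_{2q+1}$. We show that $\abs{h'y-hy}$ is negligible for every $h'$ of this type, which contradicts Lemma \ref{lem:points}.

\smallskip
\emph{Step 1: on $[y_1,y_L]$, the map $h$ is at negligible distance from an embedding $\bar h$ into $\alpha'$.} Let $t,t'$ be the linear forms of \eqref{eq:monotone} for $\alpha,\alpha'$. For $z,z'\in I$ we have
\[
\abs{t'(hz)-t'(hz')}\geq e^{-\Lambda m}\abs{z-z'}-12\rho_1.
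\]
Put $\rho_2=100e^{\Lambda m}\rho_1$. The right side is at least $38\rho_1$ whenever $\abs{t(z)-t(z')}\geq\rho_2$. Subdivide $[y_1,y_L]$ so that the increments of $t$ have modulus between $\rho_2$ and $2\rho_2$.

The function $t'\circ h$ is strictly monotone on the subdivision points. Otherwise, by the intermediate value theorem, it would take the same value at two points whose $t$-coordinates differ by at least $\rho_2$. Replace the images of the subdivision points by nearest points of $\alpha'$. This changes $t'$ by at most $4\rho_1$, so it preserves their order. Interpolating along $\alpha'$ gives $\bar h$.

\smallskip
\emph{Step 2: comparison of $h$ and $h'$.} Let $y_i'$ and $\bar h'$ be the points and the embedding associated with $h'$. Since the types agree, $y_i$ lies between $y'_{i-1}$ and $y'_{i+1}$, and $\bar h'y_i'$ lies between $\bar hy_{i-1}$ and $\bar hy_{i+1}$. Also, $\bar h$ and $\bar h'$ have the same orientation. Hence $\bar v=\bar h^{-1}\bar h'$ is defined and increasing on $[y_3,y_{L-2}]$, and
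\[
\bar v([y_i,y_j])\subset[y_{i-2},y_{j+2}],\qquad 3\leq i\leq j\leq L-2.
\]
In particular the points $y,\bar vy,\dots,\bar v^qy$ are defined, and they form a monotone sequence in $\alpha$.

The map $\bar v$ is at negligible distance from $v=h^{-1}h'$, which is $e^{2\Lambda m}$-Lipschitz. So $\bar v^qy$ is at negligible distance from $v^qy=y$. By monotonicity and \eqref{eq:monotone},
\[
\abs{\bar vy-y}\leq\abs{t(\bar v^qy)-t(y)}\leq2\abs{\bar v^qy-y}.
\]
Thus $\abs{vy-y}$ is negligible, and so is $\abs{h'y-hy}$.
\end{proof}

\begin{lemma}\label{lem:escape}
Let $E$ be thin and $\delta>0$. For every $z\in S$ there is an element of $B_{\delta k}$ that sends $z$ outside $E$.
\end{lemma}

\begin{proof}
All three elements chosen below have length at most $\delta k/(2q+1)$. Take $h$ and $P$ from Lemma \ref{lem:transverse}. By Lemmas \ref{lem:small} and \ref{lem:images}(iii), there is $u$ such that $uP$ is small and disjoint from $P$. By Lemma \ref{lem:small} again, there is $u'$ with $y:=u'z\notin P\cup uP$. The count that proves this is uniform in $z$.

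Suppose that $B_{\delta k}z\subset E$, and put $y_j=(uh)^jy$. Then $y_j$ and $hy_j$ lie in $E$ for $0\leq j<q$. If $y_j\notin P$, then $hy_j\in P$, so $y_{j+1}\in uP$, and in particular $y_{j+1}\notin P$. By induction $y_q\in uP$. But $y_q=y$, a contradiction.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{thm:growth}]
Take $g$ and $E$ from Lemma \ref{lem:singular}. Take $h$ and $P$ from Lemma \ref{lem:transverse}, with $\delta$ so small that $hE$ is thin. We may assume that $P$ is a union of $e^{o(k)}$ discs of radius $e^{-3bk}$, for some $b>0$. Put
\[
w=hg,\qquad\mc W=\{gw^{j-1},\ w^j:1\leq j<q\}.
\]

We claim that every point $x\notin E\cup hE$ is mapped into $P$ by an element of $\mc W$. Since $w(S\setminus E)\subset hE$ and $w^qx=x\notin hE$, we have $w^{q-1}x\in E$. Let $j\geq1$ be least with $w^jx\in E$. Then $y=gw^{j-1}x$ and $hy=w^jx$ both lie in $E$, so one of them lies in $P$. This proves the claim.

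Let $Y$ be the union of the boundary circles of the discs of $P$. It is a tame curve. By Lemma \ref{lem:images}(ii), the set
\[
X=E\cup hE\cup\bigcup_{v\in\mc W}v^{-1}Y
\]
is thin, and so is its $e^{-bk}$-neighborhood.

Let $z\in S$. By Lemma \ref{lem:escape}, there is $u\in B_{bk/\Lambda}$ such that the disc $\Delta=D(uz,e^{-bk})$ misses $X$. By the claim, some $v\in\mc W$ sends the center of $\Delta$ into one of the discs of $P$. As $v\Delta$ is connected and misses $Y$, all of it lies in that disc. With $\rho=e^{-2bk}$, we conclude that $vu$ maps $D(z,\rho)$ into a disc of radius $e^{-3bk}\leq\rho/4$.

Fix a large $k$ and a finite $\rho/4$-dense set $\{z_i\}$ in $S$. For every $i$, some element of $G$ maps $D(z_i,\rho)$ into some $D(z_j,\rho/2)$. Follow these transitions until an index repeats. We obtain an element of $G$ that maps a disc $D(z_i,\rho)$ into $D(z_i,\rho/2)$, contrary to (F1).
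\end{proof}

\section{Finiteness as a consequence of subexponential growth}\label{sec:finite}

We now prove Theorem \ref{thm:finite}. Suppose that $S=\Sp$ and that $G$ is infinite and has subexponential growth. Then $G$ is amenable, so it preserves a probability measure $\mu$. Point stabilizers are finite by Lemma \ref{lem:points}. So all orbits are infinite, and $\mu$ has no atoms.

We construct an almost invariant notion of length, and find more than $q$ elements that almost fix a common point. We then show that such elements are circularly ordered, which is impossible in a group of exponent $q$.

\subsection{Almost invariant lengths}

Call a continuum $K$ \emph{balanced} if every component of $\Sp\setminus K$ has $\mu$-measure at most $1/2$. If $K$ is not balanced, it has a unique complementary component $\Omega(K)$ of measure greater than $1/2$. For continua that are not balanced, $\Omega(gK)=g\Omega(K)$, and $K\subset K'$ implies $\Omega(K')\subset\Omega(K)$.

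For $n\geq1$ and a constant $c_n>0$, define a Borel measure without atoms by
\[
\ell_n(X)=c_n\sum_{g\in G}e^{-\abs g/n}\,\mc H^1(gX).
\]
The same weights are applied to Riemannian metrics in \cite{HKR20}. Here we only have convergence on suitable curves. Clearly
\begin{equation}\label{eq:almost}
\ell_n(uX)\leq e^{\abs u/n}\ell_n(X),\qquad\forall u\in G.
\end{equation}
By \eqref{eq:length} and subexponential growth, round circles have finite $\ell_n$-measure. By dominated convergence, the union of a circle about a given point and one of its radii has $\ell_n$-measure tending to zero with the radius.

A fine grid of circles is balanced, while a continuum of small diameter is not. So the infimum of $\ell_n$ over balanced continua is finite and positive. We choose $c_n$ to make it equal to $1$, and we fix a balanced continuum $\Gamma_n$ with $\ell_n(\Gamma_n)\leq1+1/n$. Let $d_n(x,y)$ be the infimum of $\ell_n$ over the arcs joining $x$ to $y$. This is a distance, for which each $u\in G$ is $e^{\abs u/n}$-Lipschitz.

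From now on we usually omit the index $n$. Note that $\Omega(K)$ is defined whenever $\ell(K)<1$. The first lemma says that a short continuum cannot cut off a distant point of $\Gamma$.

\begin{lemma}\label{lem:core}
Let $K$ be a continuum with $\ell(K)<1$, and let $z\in\Gamma\setminus\Omega(K)$. Then $d(z,K)\leq\ell(K)+1/n$.
\end{lemma}

\begin{proof}
The continuum $\Gamma$ meets $K$. Otherwise it would miss $\Omega(K)$ and would not be balanced. So $\Gamma'=K\cup(\Gamma\cap\Omega(K))$ is a continuum. Each of its complementary components misses either $\Omega(K)$ or $\Gamma$, so $\Gamma'$ is balanced. Thus $\ell(\Gamma')\geq1$, which gives
\[
\ell(\Gamma\setminus\Omega(K))\leq\ell(K)+1/n.
\]
An arc in $\Gamma$ that starts at $z$ and stops at its first point in $K$ lies in $\Gamma\setminus\Omega(K)$, and the lemma follows.
\end{proof}

The next lemma is a continuous relative of the planar separator theorem \cite{LT79}. Its proof is a coning argument, as in \cite{Gro83}.

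\begin{lemma}\label{lem:far}
For every $z\in\Sp$ there is a point $y$ that belongs to $\Omega(K)$ for every continuum $K\ni z$ with $\ell(K)<1/4$.
\end{lemma}

\begin{proof}
Suppose not. Then the sets $\hat K=\Sp\setminus\Omega(K)$, for such continua $K$, cover the sphere. So do their interiors. Indeed, a point of $\hat K\setminus K$ is interior to $\hat K$, and around a point of $K$ we may add to $K$ a small circle and a radius.

Take a triangulation so fine that the closed star of each vertex $v$ lies in one of these sets, say $\hat K_v$. Join $z$ to $v$ by an arc $p_v\subset\hat K_v$. For an oriented edge $e$ from $v$ to $v'$, the cycle $p_v+e-p_{v'}$ misses $\Omega(K_v\cup K_{v'})$. Let $\nu_e$ be its winding number function, normalized to vanish on this connected set. Reversing $e$ changes the sign of $\nu_e$.

Let $\Delta$ be a positively oriented triangle with vertices $v,v',v''$. The cycles of its three edges add up to $\partial\Delta$. So, away from the edges and the arcs, $\sum_{e\subset\partial\Delta}\nu_e$ differs from the indicator function of $\Delta$ by a constant. Both functions vanish on $\Omega(K_v\cup K_{v'}\cup K_{v''})$, which exists because the union has $\ell$-measure less than $1$. So the constant is zero.

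Now sum over all triangles, at a point that lies on none of the edges and arcs. The terms $\nu_e$ cancel in pairs, and we get $0=1$.
\end{proof}

\subsection{Elements that almost fix a point}

\begin{lemma}\label{lem:many}
There are points $z_n\in\Gamma_n$ and, for each large $n$, a set of $q+1$ elements $u\in G$ satisfying $\abs u=o(n)$ and $d_n(uz_n,z_n)=o(1)$.
\end{lemma}

\begin{proof}
We first show that $\Gamma$ does not have six pairwise disjoint translates $K_0,\dots,K_5$. Suppose it does, and let $A_{ij}$ be the hull of $K_i$ seen from a point of $K_j$. The sets $A_{ij}$ and $A_{ji}$ are disjoint and have measure at least $1/2$, so both have measure exactly $1/2$.

Now $\Gamma$ has at most two complementary components of measure $1/2$. So three indices $j\geq1$ give the same set $A_{0j}$. The three corresponding sets $A_{j0}$ have full measure in its complement, and so they intersect pairwise. By (F5) they are strictly nested. Two of them are translates of the same set, contrary to (F1).

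Let $B=B_{\sqrt n}$, and take a maximal subset of $B$ giving pairwise disjoint translates of $\Gamma$. One of these translates meets $g\Gamma$ for at least $\#B/5$ elements $g\in B$. So there are at least $\#B/5$ elements $v\in B_{2\sqrt n}$ with a point $x_v\in\Gamma$ such that $vx_v\in\Gamma$.

The set $\Gamma$ is covered by $O(1/r)$ balls of radius $r$ for $d$. Indeed, from the points of an $r$-separated subset with at least two elements we can draw disjoint subarcs of $\Gamma$ of $\ell$-measure $r/3$. Take $r=(\#B)^{-1/3}$, which tends to zero since $G$ is infinite. By the pigeonhole principle, there are distinct $v_0,\dots,v_q$ such that the points $x_{v_i}$ lie in one ball and the points $v_ix_{v_i}$ lie in one ball. By \eqref{eq:almost}, the elements $v_0^{-1}v_i$ move $z=x_{v_0}$ by $O(r)$.
\end{proof}

Fix a non-principal ultrafilter on the integers $n$. From now on, limits are taken along it and assertions hold for almost every $n$. Let $H$ be the set of sequences $u=(u_n)$ in $G$ with
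\[
\abs{u_n}=o(n)\quad\text{and}\quad d_n(u_nz_n,z_n)=o(1),
\]
modulo equality for almost every $n$. By \eqref{eq:almost}, $H$ is a group, and its elements distort $\ell$ and $d$ by factors $1+o(1)$. It has exponent $q$, and it has more than $q$ elements by Lemma \ref{lem:many}.

Let $y$ be the point given by Lemma \ref{lem:far} for $z$. In particular $d(z,y)\geq1/4$. Choose an arc $\alpha\colon[0,t_1]\to\Sp$ from $z$ to $y$, parametrized by $\ell$, with $t_1\leq d(z,y)+1/n$. Then
\begin{equation}\label{eq:geodesic}
t-1/n\leq d(z,\alpha(t))\leq t,\qquad0\leq t\leq t_1.
\end{equation}
Put $t_0=1/(20q)$.

\begin{lemma}\label{lem:disjoint}
Let $u\in H$ be non-trivial. If $u\alpha(s)=\alpha(s')$ with $s,s'\leq t_0$, then $s$ and $s'$ are $o(1)$.
\end{lemma}

\begin{proof}
By \eqref{eq:geodesic}, $s-s'=o(1)$. Suppose that $s$ has a positive limit, and put $x=\alpha(s)$. Then $d(x,ux)=o(1)$.

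Join $z$ to $uz$ and $x$ to $ux$ by short arcs, and take the unions of their images under the powers of $u$. Since $u^q=\id$, we get $u$-invariant continua $C\ni z$ and $C'\ni x$ of $\ell$-measure $o(1)$. They are at distance $s-o(1)$ from each other. The continuum
\[
K=C\cup C'\cup\bigcup_{j<q}u^j\alpha([0,s])
\]
is also invariant, and $\ell(K)<1$.

By (F4), the disc $\Omega(K)$ contains a fixed point $p$ of $u$. The larger invariant discs $\Omega(C)$ and $\Omega(C')$ contain $p$, so they do not contain the other fixed point. Hence the hulls of $C$ and $C'$ seen from $p$ intersect. By (F5), either $z\notin\Omega(C')$ or $x\notin\Omega(C)$.

In the first case, Lemma \ref{lem:core} gives $d(z,C')=o(1)$, which is false. In the second case, the arc $\alpha([s,t_1])$ joins $x$ to $y$ and misses $C$, by \eqref{eq:geodesic}. So $y\notin\Omega(C)$, contrary to the choice of $y$.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{thm:finite}]
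We define a circular order on $H$. Let $Q\subset H$ have three or four elements. Choose a continuum $C$ of $\ell$-measure $o(1)$ containing the points $uz$ for $u\in Q$, and put
\[
K=C\cup\bigcup_{u\in Q}u\alpha([0,t_0/2]),\qquad\beta_u=u\alpha([t_0/2,t_0]).
\]
Then $\ell(K)\leq1/10+o(1)$. By Lemma \ref{lem:disjoint} and \eqref{eq:geodesic}, the arcs $\beta_u$ are pairwise disjoint, and each $u\alpha((t_0/2,t_1])$ misses $K$. Moreover $uy\in\Omega(K)$, by Lemma \ref{lem:far} applied to $u^{-1}K$. So each $\beta_u$ lies in the open disc $\Omega(K)$, except for its initial point, which is on the boundary. These arcs determine distinct prime ends of $\Omega(K)$, and hence a circular order on $Q$.

The order of three elements can be read as follows. Take a tripod in $\Omega(K)$ whose legs approach the boundary along the three arcs, and look at the order of the legs around its center. If $K$ is replaced by a larger continuum of the same kind, a tripod for the larger one is also a tripod for $K$. So the order of three elements depends neither on $C$ nor on the set $Q$ containing them. The axioms of a circular order involve at most four elements, so we have defined a circular order on $H$. It is left-invariant, because the elements of $G$ preserve $\mu$ and the orientation.

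A countable group with a left-invariant circular order embeds in $\Homeo_+(\mathbb S^1)$ \cite[\S2.2]{Cal04}. A periodic subgroup of $\Homeo_+(\mathbb S^1)$ acts freely, so it is abelian by H\"older's theorem \cite[\S2.2]{Nav11}, and its finite subgroups are cyclic. Hence every finitely generated subgroup of $H$ is cyclic of order at most $q$. This is impossible, since $H$ has more than $q$ elements.
\end{proof}

\section{Some questions}

Our proof does not treat periodic groups of unbounded exponent. The bound $q$ is used in the counting arguments, and above all to keep the set $\mc W$ bounded at the end of \S\ref{sec:growth}.

\begin{question}
Is every finitely generated periodic subgroup of $\Diff^\infty(\Sp)$ finite?
\end{question}

Theorem \ref{thm:criterion} holds in any dimension, so Theorem A extends to every closed manifold for which Theorem B holds. The semialgebraic approximation, however, needs infinite smoothness and the vanishing of entropy, and we obtain the latter only in dimension two.

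\begin{question}
Does Theorem B hold for $\Diff^2(\Sp)$? Does it hold for $\Diff^\infty(\mathbb S^3)$?
\end{question}

\end{document}
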